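\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathtools,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\bD}{\mathbb{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fL}{\mathfrak{L}}
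\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tE}{\widetilde{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\preCY}{preCY}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\tr}{tr}
\newcommand{\act}{\mathrm{act}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\red}{\mathrm{red}}

\title[Pre-Calabi-Yau structures and additive Poisson structures]{Pre-Calabi-Yau structures and additive Poisson structures on moduli of objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

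\begin{document}

\begin{abstract}
We show that an $n$-pre-Calabi-Yau structure on a dg category of finite type induces a $(2-n)$-shifted Poisson structure on its whole moduli stack of objects, with no condition on gradings or Tor-amplitudes. For a smooth and proper dg category we prove the converse: the space of $n$-pre-Calabi-Yau structures is equivalent to the space of $(2-n)$-shifted Poisson structures on the moduli stack that are additive under direct sums. We also determine all polyvector fields on this stack in terms of its global functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has three goals:
\begin{enumerate}
\item[(a)] Starting from a pre-Calabi-Yau structure, construct a shifted Poisson structure on the whole moduli stack of objects.
\item[(b)] Characterize the shifted Poisson structures that arise in this way, so that the Kontsevich-Rosenberg principle for them becomes an equivalence.
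\item[(c)] Determine the polyvector fields on the moduli stack of objects.
\end{enumerate}

We work over a field $k$ of characteristic zero. Let $A$ be a dg algebra, and let $\cM_A$ be the derived stack of $A$-modules that are perfect over the base \cite{TV07}. The main theorem of Yeung \cite{Yeu} concerns a non-positively graded $A$ and the open substack $\cM_A^{[0,0]}$ of modules of Tor-amplitude $[0,0]$. It says that an $n$-Calabi-Yau structure on $A$ gives this substack a $(2-n)$-shifted symplectic structure, and that an $n$-pre-Calabi-Yau structure gives it a $(2-n)$-shifted Poisson structure. Brav and Dyckerhoff \cite{BD21} proved the first statement for all of $\cM_A$. Goal (a) is the corresponding extension of the second.

For goal (b) we use the direct sum map $\oplus:\cM_A\times\cM_A\to\cM_A$. A decomposition $E\oplus F$ is the same as an involution of this module, so $\oplus$ behaves like the inclusion of a fixed locus. Poisson structures restrict to fixed loci. Hence a shifted Poisson structure $\pi$ on $\cM_A$ gives one on $\cM_A\times\cM_A$, denoted by $\oplus^*\pi$. Its polyvectors are obtained by discarding the summands $\RHom_A(E,F)[1]$ and $\RHom_A(F,E)[1]$ of the tangent complex. An \emph{additive} shifted Poisson structure is a structure $\pi$ with a homotopy
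\[
\oplus^*\pi\;\simeq\;\pi\boxplus\pi
\]
to the product structure, together with the higher coherences for sums of any finite number of modules (Definition \ref{def_additive}). These form a space $\Pois^{\oplus}$. Our main result is the following.

\begin{thm}[=Theorems \ref{thm_trace}, \ref{thm_additive}, \ref{thm_converse}]\label{thm_intro}
Let $A$ be a dg algebra of finite type, and let $n$ be an integer.
\begin{enumerate}
\item Every $n$-pre-Calabi-Yau structure on $A$ induces a $(2-n)$-shifted Poisson structure on $\cM_A$. This structure is additive: there is a map of spaces
\[
\preCY(A,n)\longrightarrow\Pois^{\oplus}(\cM_A,2-n).
\]
\item If $A$ is also proper, {\it i.e.,} if $A$ is smooth and proper, then this map is an equivalence.
\end{enumerate}
\end{thm}

The theorem applies to dg categories by Morita invariance (Remark \ref{rem_morita}). Both parts also hold for the stack of perfect modules over a proper algebra that is not smooth, whenever that stack is algebraic. Part (2) is false without properness, and false without additivity (Examples \ref{ex_weyl} and \ref{ex_point}).

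The answer to (c) gives information on Poisson structures that are not assumed to be additive. Let $\fL$ be the sum of the cyclic invariant higher Hochschild complexes of $A$, and write $\cO(X)$ for the derived global functions on $X$.

\begin{thm}[=Theorem \ref{thm_retract}]
Let $A$ be smooth and proper, and let $\cN\subset\cM_A$ be open and closed. Then
\[
\Pol(\cN,2-n)\;\simeq\;\cO(\cN)\otimes\Sym(\fL)
\]
as weight graded commutative algebras. If $\cN$ has a $k$-point, then $\preCY(A,n)$ is a retract of the space of all $(2-n)$-shifted Poisson structures on $\cN$.
\end{thm}

We now describe the proofs. The trace map of \cite{Yeu} is written in the matrix entries of a representation. A family $E$ of perfect complexes over a base $B$ has no preferred matrix entries. We take traces instead over an auxiliary free module $W\otimes A$, and carry them to $B$ along the correspondence formed by the morphisms between the two modules. The polyvectors for which this correspondence is coisotropic contain a Lie subalgebra $\fC$, which is quasi-isomorphic to $\fL$ and maps to $\Pol(B)$. The converse rests on a Schur-Weyl duality for the universal family (Theorem \ref{thm_SW}). It is proved by rotating exact triangles, so it is essential to work with the whole stack $\cM_A$.

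The existence statement in Theorem \ref{thm_intro}(1) was put forward as an expectation by Kontsevich, Takeda and Vlassopoulos \cite[\S1.2]{KTV}. The closest work is that of Pridham \cite{Pri20}. He identifies pre-Calabi-Yau structures with double Poisson structures on a noncommutative quotient prestack, and obtains Poisson structures on moduli of modules from relative Calabi-Yau structures. As noted in \cite{KTV}, this gives a version of the existence statement for finite dimensional algebras. We know of no earlier result that recovers pre-Calabi-Yau structures from the commutative moduli stack.

Several ideas are borrowed. That noncommutative objects should be the primitives among their commutative shadows goes back to the Loday-Quillen-Tsygan theorem and to Kontsevich \cite{Kon93}. The Lie algebra $\fC$ is modelled on the relative polyvectors of Melani and Safronov \cite{MS18}. Restriction to fixed loci is the Poisson involution theorem (see \cite{Xu03}). Lemma \ref{lem_vanish} is a variant of Pirashvili's vanishing lemma in functor homology (see \cite{Pir00}).

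\section{Some calculus of traces}\label{sec_calculus}

Fix $n$, and put $m=2-n$. Gradings are cohomological, modules are left modules, and signs follow the Koszul rule. Limits are homotopy limits. A \emph{Lie algebra} means a complex $\fg=\bigoplus_{r\geq1}\fg_r$ such that $\fg[m+1]$ is a dg Lie algebra with bracket of weight $-1$. Poisson algebras have a bracket of the same degree and weight, and live in weights $\geq0$. As in \cite{CPTVV,Yeu}, we put
\[
\MC(\fg)=\Map\bigl(k(2)[-1],\fg[m+1]\bigr),
\]
the mapping space of weight graded dg Lie algebras, where the source lies in weight $2$ and degree $1$. This functor preserves limits and depends only on $\fg_{\geq2}$. The symbol $\doteq$ means equality up to a non-zero rational factor depending only on $m$ and the weight.

\subsection{Higher Hochschild cochains as traces}

For a bimodule $M$ over $A^{\otimes r}$, let
\[
C^{(r)}(M)=\Hom_k\bigl(T(A[1])^{\otimes r},M\bigr)\otimes k[-m]^{\otimes r},
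\]
with the Hochschild differential in each of the $r$ slots. It computes $\RHom_{(A^{\otimes r})^e}(A^{\otimes r},M)[-mr]$. The crossed product of $A^{\otimes r}$ with the symmetric group $\Sigma_r$ is a sum of bimodules $A^{\otimes r}\sigma$, for $\sigma\in\Sigma_r$. Let $\tau$ be an $r$-cycle, generating the group $C_r$, and set
\[
\fL_r=C^{(r)}(A^{\otimes r}\tau)_{C_r},\qquad \fL=\bigoplus_{r\geq1}\fL_r .
\]
The norm map identifies $\fL_r$ with the complex $C_H^{(r)}(A,m)^{C_r}$ of \cite[\S2.4]{Yeu}. With the necklace bracket of \cite{KTV,Yeu}, $\fL$ is a Lie algebra, and $\preCY(A,n)=\MC(\fL)$.

We recall the description of this bracket by words. Choose a homogeneous basis $(a_i)$ of $A$, and take letters $x^i$ of degree $1-|a_i|$ and $\xi_i$ of degree $|a_i|+m$. Write $x^i$ for an input $a_i$, and $\xi_i$ for an output $a_i$. An element of $\fL_r$ is then a series of cyclic words, each with $r$ letters $\xi$. The series is \emph{admissible}: only finitely many of its terms have a given multiset of letters $x$. The bracket of two words is the sum over all ways to erase $\xi_i$ from one and $x^i$ from the other, and to splice the remainders. The differential is $\{\mu,-\}$, where $\mu\in\fL_1$ is the dg algebra structure.

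Let $W$ be a finite dimensional vector space and $\fh=\End(W)\otimes A$. The Chevalley-Eilenberg complex
\[
H_W=\bigoplus_r C^*\bigl(\fh,\Sym^r(\fh[-m])\bigr)
\]
is a Poisson algebra, with bracket given by the pairing of $\fh$ with its dual. Arrange its generators into matrices $x^i,\xi_i\in\End(W)\otimes H_W$, so that $\{(\xi_i)_{ab},(x^j)_{cd}\}=\delta_i^j\delta_{ad}\delta_{bc}$. For words $u,v,u',v'$, the displayed pair of letters in $\{(u\xi_iv)_{ab},(u'x^iv')_{cd}\}$ contributes
\begin{equation}\label{eq_splice}
\pm\,(uv')_{ad}\,(u'v)_{cb}.
\end{equation}
Taking traces of both arguments, we see that $\tr:\fL\to H_W$ preserves brackets and differentials. This description also fixes the signs in $\fL$.

\begin{rem}\label{rem_morita}
The Lie algebra $\fL$ is defined for any small dg category. Restriction to a full subcategory preserves the bracket. It is a quasi-isomorphism if the inclusion is a Morita equivalence, since $\fL_r$ is built from a derived Hom of bimodules. A dg category of finite type and the endomorphism algebra of a generator are full subcategories of the same category of perfect modules. It therefore suffices to treat dg algebras.
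\end{rem}

\subsection{Families}

Formal localization produces algebras in graded mixed complexes \cite{CPTVV}, so we work in that category, with the projective model structures. In this section $\Hom_B$ denotes the Tate realization of the internal Hom. Its elements are series of $B$-linear maps that are homogeneous for the mixed grading, of mixed degrees bounded below. Its differential is the total one, denoted by $d$. These are ordinary complexes, and they compose and tensor in the usual way. On a first reading one may take all objects to be ordinary complexes.

\begin{defn}
Let $S$ be a finite set. An \emph{$S$-family} consists of a map $\bD\to B$ of commutative algebras and $A\otimes B$-modules $E_s$, for $s\in S$. It is \emph{cofibrant} if $\bD$ is cofibrant, $\bD\to B$ is a cofibration, and each $E_s$ is cofibrant.
\end{defn}

Fix a cofibrant $S$-family, and write $\Omega=\Omega^1_{B/\bD}$. The $\bD$-linear multiderivations form the Poisson algebra
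\[
\Pol(B)=\bigoplus_{r\geq0}\Hom_B\bigl(\Sym^r_B(\Omega[m+1]),B\bigr).
\]
Let $|B|$ be its part of weight $0$, and $\fP$ its part of positive weight. For $\vec s\in S^r$ write $E_{\vec s}=E_{s_1}\otimes_B\cdots\otimes_BE_{s_r}$, and set
\begin{equation}\label{eq_N}
\End^{(r)}=\bigoplus_{\vec s\in S^r}\Hom_B(E_{\vec s},E_{\vec s}),\qquad
\fN=\bigoplus_{r\geq1}C^{(r)}\bigl(\End^{(r)}\bigr)_{\Sigma_r}.
\end{equation}

Both $\fL^S$ and $\fP$ map to $\fN$. A permutation $\sigma$ acts on $E_{\vec s}$ if it fixes $\vec s$, that is, if $\vec s$ is a function on the set $c(\sigma)$ of cycles of $\sigma$. This gives a $\Sigma_r$-equivariant map of bimodules
\begin{equation}\label{eq_sw}
\bigoplus_{\sigma\in\Sigma_r}A^{\otimes r}\sigma\otimes|B|\otimes(k^S)^{\otimes c(\sigma)}\longrightarrow\End^{(r)}.
\end{equation}
Taking $\sigma=\tau$ and $1\in|B|$, we obtain a map of complexes $\act:\fL^S\to\fN$.

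Next, each $E_s$ is projective over $A\otimes B$ once differentials are forgotten. It therefore has an $A$-linear connection $\nabla:E_s\to\Omega\otimes_BE_s$. The Atiyah cocycle $\mathrm{At}=[d,\nabla]$ is $A\otimes B$-linear. Contracting a polyvector of weight $r$ with $\mathrm{At}^{\otimes r}$ gives an $A^{\otimes r}$-linear endomorphism of each $E_{\vec s}$. This defines a map of complexes $\kappa:\fP\to\fN$, whose homotopy class does not depend on $\nabla$.

\begin{defn}
The family is \emph{\'etale} if $\kappa$ is a quasi-isomorphism.
\end{defn}

For an \'etale family, we want to promote $\kappa^{-1}\circ\act$ to a map of Lie algebras.

\subsection{Open polyvectors}

Let $\tE_s=E_s\oplus E_s[-1]$ be the shifted cone of the identity. It contains $E_s[-1]$ as a submodule with quotient $E_s$. It has the $A\otimes B$-linear contraction $h$, which maps $E_s[-1]$ identically to $E_s$. For a tuple $W=(W_s)_{s\in S}$ of finite dimensional vector spaces, put
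\[
\fh=\bigoplus_s\End(W_s)\otimes A,\qquad B_W=\Sym_B\Bigl(\bigoplus_sW_s\otimes\tE_s\Bigr).
\]
Then $\fh$ acts on $B_W$ by derivations. It preserves the ideal $I_W$ generated by the submodules $W_s\otimes E_s[-1]$. We define $H_W$ and $\tr:\fL^S\to H_W$ as before, with one set of matrices for each $s$.

Let $P_W\subset\Pol(B_W)$ consist of the multiderivations that preserve the polynomial degree in each $W_s\otimes\tE_s$. Let $\Sym(\fh[-m])\otimes P_W$ be the Koszul complex in which $y\in\fh$ is sent to the vector field by which it acts. Weight by weight, define
\[
\cH_W=C^*\bigl(\fh,\Sym(\fh[-m])\otimes P_W\bigr).
\]
This is a Poisson algebra of multiderivations of $C^*(\fh,B_W)$. Its bracket is the sum of the brackets of $H_W$ and $P_W$. Its differential is that of $P_W$ plus the bracket with the Chevalley-Eilenberg vector field $\tr\mu+\gamma$, where $\gamma\in C^1(\fh,P_W)$ is the action.

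The algebra $\cH_W$ is too large for our purpose, since it contains products with arbitrary traces. We single out the elements with no trace factor. Connections on the $\tE_s$ give a splitting
\[
\Omega^1_{B_W/\bD}\cong B_W\otimes_B\Bigl(\Omega\oplus\bigoplus_sW_s\otimes\tE_s\Bigr).
\]
Let $p,q\geq0$ and $\vec s\in S^q$, and consider a map
\begin{equation}\label{eq_coeff}
F\in\Hom_B\Bigl(\Sym^p_B(\Omega[m+1])\otimes_B\bigotimes_{j=1}^q\tE_{s_j}[m+1],\;\tE_{\vec s}\Bigr).
\end{equation}
For $g_j\in\End(W_{s_j})$, the symmetrization of $F\otimes g_1\otimes\cdots\otimes g_q$ is, by this splitting, an element $F\langle g_1,\ldots,g_q\rangle\in P_W$ of weight $p+q$. Substituting for $g_j$ a possibly empty word $w_j$ in the matrices $x^i,\xi_i$, we obtain $F\langle w_1,\ldots,w_q\rangle\in\cH_W$.

\begin{defn}
An \emph{open polyvector} of weight $r\geq1$ is an element of $\prod_W\cH_W$ given by an admissible series of terms $F\langle w_1,\ldots,w_q\rangle$ of weight $r$, whose coefficients $F$ do not depend on $W$. They form a weight graded space $\fO$. Define
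\[
\fD=\{(\lambda,\tr\lambda+o)\mid\lambda\in\fL^S,\ o\in\fO\}\subset\fL^S\times\prod_W\cH_W .
\]
\end{defn}

The coefficients of an open polyvector are unique up to simultaneous permutation of the $q$ slots. Indeed, by the second fundamental theorem of invariant theory, any finitely many distinct operators $(w_1\otimes\cdots\otimes w_q)\sigma$ on a $q$-fold tensor power of $W$ are linearly independent when $W$ is large.

\begin{lem}\label{lem_open}
The space $\fO$ does not depend on the connections. Moreover $\fD$ is a Lie algebra, and $\fO$ is an ideal in it.
\end{lem}

\begin{proof}
Two connections differ by a map $\tE_s\to\Omega\otimes_B\tE_s$, which acts as the identity on $W_s$. So a change of connection adds to $F\langle\vec g\rangle$ terms of the form $F'\langle\vec g,1,\ldots,1\rangle$. Similarly, the differential of $P_W$ sends $F\langle\vec g\rangle$ to $(dF)\langle\vec g\rangle$ plus terms $F'\langle\vec g,1\rangle$ coming from $[d,\nabla]$.

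The Schouten bracket of $F\langle\vec g\rangle$ and $F'\langle\vec g\,'\rangle$ in $P_W$ has three kinds of terms. In the first, one coefficient is differentiated covariantly along an $\Omega$-argument of the other, and the list of matrices is $(\vec g,\vec g\,')$. In the second, an output of one coefficient is inserted in an $\tE$-argument of the other, and the two corresponding matrices are multiplied. In the third, an $\Omega$-argument of each is contracted with the curvature, and the list is $(\vec g,\vec g\,',1)$. The new coefficients do not depend on $W$ or on the matrices. Hence the bracket of $P_W$ preserves open polyvectors.

For the bracket of $H_W$ we use \eqref{eq_splice}. It replaces two words by two words, composed with a transposition of two factors $W_s$. Since the values lie in a symmetric power, this transposition can be moved to the factors $\tE_s$, that is, into the coefficient. If one argument is a trace, then \eqref{eq_splice} gives the single word $u'vuv'$. These operations preserve admissibility, as they do in $\fL$. Thus $\{\fO,\fO\}$ and $\{\tr\fL^S,\fO\}$ lie in $\fO$. Finally, $\gamma=\sum_i\pm a_i\langle x^i\rangle$ is open, so the differential preserves both $\fO$ and $\fD$.
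\end{proof}

\begin{prop}\label{prop_local}
There are maps of complexes
\[
\rho:\fD\to\fP,\qquad\nu:\fD\to\fN,\qquad\zeta:\fL^S\to\fD,
\]
independent of the connections, with the following properties.
\begin{enumerate}
\item The map $\rho$ preserves brackets, and $\rho|_{\fO}$ is a quasi-isomorphism.
\item The map $\nu$ is surjective, and $\fC=\ker\nu$ is a Lie subalgebra.
\item The map $\rho|_{\fO}$ has a section $\ell$ with $\nu\ell\doteq\kappa$.
\item The map $\zeta$ is a section of $\fD\to\fL^S$, with $\rho\zeta=0$ and $\nu\zeta\doteq\act$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend the $A$-linear connection $\nabla$ diagonally to $\tE_s$, and put $\widetilde\nabla=\nabla-h\circ[d,\nabla]$. This is an $A$-linear connection. It equals $[d,h\nabla]$, so it commutes with $d$.

(1) Elements of $P_W$ preserve the subalgebra $B\subset B_W$ of polynomial degree $0$. Restriction is a Poisson map $P_W\to\Pol(B)$, and it kills $\gamma$. It sends an open polyvector $o$ to its term $o_0\in\fP$ with $q=0$. The bracket of a trace with an open polyvector has no such term. So $\rho(\lambda,\tr\lambda+o)=o_0$ is a map of Lie algebras.

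Express open polyvectors by means of $\widetilde\nabla$. Then the decomposition of $P_W$ by $(p,q)$ is preserved by $d$ and by $\fh$. The Koszul differential raises $q$ by one, and the rest of the differential of $\fO$ preserves $q$. So $\ker(\rho|_{\fO})$ has a filtration, finite in each weight, with one graded piece for each $q\geq1$. Compose the coefficients \eqref{eq_coeff} with $\frac1q\sum_jh_j$, where $h_j$ is $h$ on the $j$-th output. This comes from an $\fh$-equivariant contraction of the summands $(p,q)$ of $P_W$, so it contracts the $q$-th piece. Hence the kernel is acyclic. Surjectivity of $\rho|_{\fO}$ is clear.

(2) Given an element of $\cH_W$ of weight $r\geq1$, set $\xi=0$, evaluate on $r$ elements of $\bigoplus W_s\otimes E_s[-1]$, and reduce modulo $I_W$. The result lies in
\[
C^*\Bigl(\fh,\Hom_B\bigl(\Sym^r_B({\textstyle\bigoplus}\,W_s\otimes E_s[m]),\Sym^r_B({\textstyle\bigoplus}\,W_s\otimes E_s)\bigr)\Bigr).
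\]
This is a map of complexes, because $d$ and $\fh$ preserve $I_W$. Its kernel consists of the multiderivations that take values in the ideal $C^*(\fh,I_W)$ when all their arguments lie in it. The bracket is a sum of composites, so this kernel is closed under the bracket.

The map kills traces, since each contains a letter $\xi$. On an open polyvector, written by means of $\nabla$, it retains the terms with $p=0$ and with no letter $\xi$, and takes the component $\bigotimes_j E_{s_j}[m]\to E_{\vec s}$ of their coefficients. Such components are arbitrary. So the image of $\fD$ is the space of series indexed by $r$-tuples of words in the $x^i$, with coefficients in $\End^{(r)}$, modulo $\Sigma_r$. The Chevalley-Eilenberg differential acts on each word by the bar differential. It also adds a letter $x^i$ at either end of the $j$-th word, while $a_i$ acts on the $j$-th output or input. This is the Hochschild differential, so the image is the complex $\fN$. This defines $\nu$.

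(3) Let $\ell(\pi)=\pi\langle\,\rangle$, formed with $\widetilde\nabla$. It is $\fh$-invariant and involves no letters, so $\ell$ is a map of complexes. The composite of $\widetilde\nabla:E_s[-1]\to\Omega\otimes_B\tE_s$ with the projection to $\Omega\otimes_BE_s$ is $\pm\mathrm{At}$. Hence $\nu\ell\doteq\kappa$.

(4) For $y\in\fh$, let $\iota(y)\in P_W$ be the $B$-linear vector field extending $h\circ y$. The map $\iota$ is an $\fh$-equivariant null-homotopy of the action. For the appropriate sign, $y\mapsto y\pm\iota(y)$ is therefore an equivariant map of complexes from $\fh[-m]$ to the Koszul complex. It induces a map of commutative dg algebras $H_W\to\cH_W$. This map fixes $x^i$ and sends $\xi_i$ to $\xi_i\pm\iota_i$, where $\iota_i$ is obtained by applying $\iota$ to the entries of $\xi_i$. Define
\[
\zeta(\lambda)=\bigl(\lambda,\ \tr\lambda(x,\xi\pm\iota)\bigr).
\]
The matrix $\iota_i$ is the tensor product of $ha_i$ with the flip of $W_s\otimes W_s$. Here one factor $W_s$ carries the matrix indices and the other belongs to $B_W$. Thus for $q\geq1$,
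\[
\tr(w_1\iota_{i_1}\cdots w_q\iota_{i_q})=F\langle w_1,\ldots,w_q\rangle,
\]
where $F$ is $ha_{i_1}\otimes\cdots\otimes ha_{i_q}$ composed with the cyclic permutation, up to the normalization of the symmetrization. So $\zeta(\lambda)\in\fD$, and it has no term with $q=0$. The map $\nu$ retains only the term in which every $\xi$ has been replaced by $\iota$, and this term is $\doteq\act(\lambda)$.
\end{proof}

\begin{cor}\label{cor_local}
For an \'etale family, the projection $\fC\to\fL^S$ is a quasi-isomorphism. Hence
\[
\Psi\,:\,\fL^S\xleftarrow{\ \sim\ }\fC\xrightarrow{\ \rho\ }\fP
\]
is a morphism in the $\infty$-category of Lie algebras. Under the quasi-isomorphisms $\fP\xleftarrow{\rho}\fO\xrightarrow{\nu}\fN$, its underlying map of complexes is $\doteq\act$.
\end{cor}

\begin{proof}
As a complex, $\fD=\zeta(\fL^S)\oplus\fO$. So $\fC=\{(\lambda,o)\mid\nu(o)=-\nu\zeta(\lambda)\}$. The map $\nu|_{\fO}$ is surjective by the proof of (2), and it is a quasi-isomorphism by (1) and (3). Both claims follow.
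\end{proof}

\subsection{Functoriality}

We call the collection of $\fL^S$, $\fD$, $\fO$, $\fC$, $\fP$, $\fN$ and the two sides of \eqref{eq_sw} the \emph{package} of the family. It includes the brackets, the actions on \eqref{eq_sw}, and all the maps above except $\ell$ and $\kappa$.

To treat direct sums we need an equivariant version. For a finite set $U$ write $G_U=\{\pm1\}^U$. A map $U\to S$ induces $G_S\to G_U$. An $S$-family is \emph{graded by $U\to S$} if it has an action of $G_U$, trivial on $\bD$ and commuting with $A$, such that $G_S$ acts trivially on $B$ and by the $s$-th sign on $E_s$. The package of a graded family is obtained by taking $G_U$-invariants. Proposition \ref{prop_local} and Corollary \ref{cor_local} remain valid for it, since invariants are exact.

There are three operations on graded families.
\begin{enumerate}
\item[(a)] Base change along $\bD\to\bD'$, and restriction of the action along a factorization $U\to U'\to S$.
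\item[(b)] The external product of finitely many families. We tensor the algebras $\bD$ and the algebras $B$ over $k$, extend scalars on the modules, and take the disjoint unions of the sets $U$ and of the sets $S$.
\item[(c)] Fixed points along a factorization $U\to S'\to S$. Let $\bar B$ be the largest quotient algebra of $B$ on which $G_{S'}$ acts trivially. For $s'\mapsto s$, let $\bar E_{s'}$ be the summand of $\bar B\otimes_BE_s$ on which $G_{S'}$ acts by the $s'$-th sign. This is an $S'$-family graded by $U\to S'$.
\end{enumerate}

\begin{lem}\label{lem_operations}
These operations induce maps of packages, compatibly with composition. In \textup{(b)} the source is the direct sum of the packages of the factors. On $\fL^S=\fL\otimes k^S$, and on the factors $k^S$ in \eqref{eq_sw}, the map is extension by zero in \textup{(b)} and pullback in \textup{(c)}.
\end{lem}

\begin{proof}
Case (a) is immediate. In case (b), $B_W$ is the tensor product of the corresponding algebras of the factors, while $\fh$, $\gamma$, $\iota$ and $I_W$ are sums. We extend a multiderivation of one factor linearly over the others. Those from different factors commute, and the claim follows.

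For (c), let a finite abelian group $G$ of exponent $2$ act on a commutative algebra $C$. Let $\mathfrak a$ be the ideal generated by the non-trivial isotypic components. Then $C^G\to C/\mathfrak a$ is surjective, and its kernel is spanned by products $uv$ of two elements of such a component. If one argument of a multiderivation is $uv$, then its value lies in $\mathfrak a$ by the Leibniz rule. So an invariant multiderivation, restricted to $C^G$, descends to $C/\mathfrak a$. This preserves brackets, because invariant multiderivations preserve $C^G$.

Given $W'=(W'_{s'})$, put $W_s=\bigoplus_{s'\mapsto s}W'_{s'}$. Let $G=G_{S'}$ act on $W'_{s'}$ by the $s'$-th sign, and hence on $\fh$ and diagonally on $B_W$. An element of $\fD$ is invariant under the automorphisms of $W$, and under $G_U$. Its $W$-component is therefore $G$-invariant. Apply the previous paragraph, one Chevalley-Eilenberg degree at a time, to the quotient map
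\[
C^*(\fh,B_W)\longrightarrow C^*(\fh',\bar B_{W'}),
\]
where $\fh'\subset\fh$ is the block diagonal subalgebra. The matrices $x^i$, $\xi_i$ and $\iota_i$ are replaced by their diagonal blocks. So a trace over $W_s$ becomes the sum of the traces over the $W'_{s'}$, and $\gamma$ and $\zeta$ are preserved. Using an invariant connection, $F\langle\vec w\rangle$ becomes $\sum_{\vec s\,'}\bar F_{\vec s\,'}\langle\vec w\rangle$. Here $\bar F_{\vec s\,'}$ is the block of $\bar B\otimes_BF$ whose $j$-th input and $j$-th output both have sign $s'_j$, and whose $\Omega$-arguments are invariant. Taking diagonal blocks also defines the map on $\End^{(r)}$, and then $\nu$ and $\rho$ are preserved. Finally, the diagonal block of a permutation $\sigma$ on $\bar E_{\vec s\,'}$ is $\sigma$ if $\sigma$ fixes $\vec s\,'$, and is zero otherwise. This gives the assertion on \eqref{eq_sw}.
\end{proof}

Weak equivalences are handled by the usual device of polyvectors on diagrams; compare \cite[\S1.4]{CPTVV} and \cite[\S2]{Pri17}. Let $\varphi:(B,E)\to(B',E')$ be a trivial cofibration of cofibrant graded families over the same $\bD$. Two multiderivations, or two endomorphisms, are \emph{related} if they are intertwined by $\varphi$. Two elements of $\fD$ are related if they have the same $\lambda$ and their components in $P_W$ are related.

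\begin{lem}\label{lem_related}
The related pairs form a package. Its two projections are quasi-isomorphisms, and the first is surjective on $\fP$, $\fO$, $\fD$, $\End^{(r)}$ and $\fN$.
\end{lem}

\begin{proof}
Relatedness is preserved by brackets and by the maps in a package. Each of $\fP_r$, $\End^{(r)}$ and \eqref{eq_coeff} is a sum of complexes $\Hom_B(M,N)$ with $M$ cofibrant. The related pairs form
\[
\Hom_B(M,N)\times_{\Hom_B(M,N')}\Hom_{B'}(M',N').
\]
Here $N\to N'$ is a weak equivalence and $B'\otimes_BM\to M'$ is a trivial cofibration. So both maps to the middle term are quasi-isomorphisms, and the right one is surjective. This treats $\fP$, $\End^{(r)}$ and $\fN$.

Choose an invariant connection on $E'$ extending one on $E$. Then open polyvectors are related exactly when their symmetrized coefficients are. This gives surjectivity for $\fO$ and $\fD$. The proof of Proposition \ref{prop_local}(1) applies to related pairs, and gives the quasi-isomorphisms. Finally, $\nu$ has a natural graded linear section: regard an element of $\End^{(r)}$ as a coefficient with $p=0$, using $\tE=E\oplus E[-1]$. So $\nu$ is surjective on related pairs, and the claim for $\fC$ follows.
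\end{proof}

A \emph{shape} is a diagram $U\to S\to T$ of finite sets. We write $U_t$ and $S_t$ for the fibers over $t\in T$. A morphism to $U'\to S'\to T'$ is a sequence
\begin{equation}\label{eq_shape}
U\to U'\to S'\to S\to T\to T'
\end{equation}
whose composites $U\to S$ and $S'\to T'$ are the given maps. A \emph{system} of shape $U\to S\to T$ consists of an $S_t$-family graded by $U_t$ for each $t$. Its package is the direct sum over $t$.

A morphism of shapes acts on systems by restriction of the action, fixed points and external products. These are left Quillen functors, since their right adjoints preserve surjections and quasi-isomorphisms. A morphism of systems over \eqref{eq_shape} is a map from this direct image of the source to the target. We call it \emph{special} if the map from the derived direct image becomes a weak equivalence after base change to the algebras $\bD$ of the target.

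\begin{prop}\label{prop_glue}
Consider a diagram of systems with special transition maps, indexed by a small $\infty$-category $\cI$. Then the packages of cofibrant models form a diagram indexed by $\cI$. If all the families are \'etale, then the morphism $\Psi$ and the identification in Corollary \ref{cor_local} are natural on $\cI$.
\end{prop}

\begin{proof}
There is a localization $K\to\cI$, where $K$ is a poset in which every element has finitely many predecessors (see \cite[Tag 02MD]{Ker} and its proof). Over $K$, the diagram is represented by a strict Reedy cofibrant section \cite{Bal18}. For $i<j$, its transition map is then a composite of operations (a)--(c), followed by a trivial cofibration.

To a chain $i_0<\cdots<i_l$ attach the package of tuples $(c_0,\ldots,c_l)$ such that, for all $a<b$, the image of $c_a$ under Lemma \ref{lem_operations} is related to $c_b$. The operations preserve relatedness, so it suffices to ask this for $b=a+1$. By Lemma \ref{lem_related} and induction on $l$, the projection to $c_0$ is a quasi-isomorphism. For $\fC$ we use again the natural section of $\nu$.

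Restriction to subchains is strictly functorial, and it inverts the restrictions that preserve the least element. The functor sending a chain to its least element is the localization at these maps. We thus obtain a diagram on $K$. By Lemma \ref{lem_related}, it inverts the maps that become invertible in $\cI$, so it descends to $\cI$. Two sets of choices are compared by the same construction on $\cI\times\Delta^1$.
\end{proof}

\section{Shifted Poisson structures on moduli of objects}

\subsection{Formal localization}

Call a derived stack $X$ \emph{algebraic} if it is a union of open substacks that are derived Artin and locally of finite presentation. We recall what we need from \cite[\S\S2.2--2.4, 3.1]{CPTVV}. Shifts of polyvectors are indexed as in \cite[\S1.2]{MS18}.

Let $\cI(X)$ be the $\infty$-category of pairs $(R,x)$, where $R$ is an almost finitely presented connective commutative dg algebra, possibly zero, and $x\in X(R_{\red})$. Let $\widehat X_x=X\times_{X_{DR}}\Spec R$. The colimit of these formal stacks is $X$. Formal localization provides a map $\bD(R)\to\cB_x$ of graded mixed commutative algebras, and a symmetric monoidal functor $\phi$ from $\Perf(\widehat X_x)$ to $\cB_x$-modules. They are natural in $(X,R,x)$, and have the following properties.
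\begin{enumerate}
\item[(F1)] Both algebras lie in non-negative mixed degrees, with $R_{\red}$ in degree zero. After forgetting the mixed differential,
\[
R_{\red}\otimes_{\bD(R)}\cB_x\simeq\Sym_{R_{\red}}(x^*\bL_X),\qquad\phi(\cF)\simeq\cB_x\otimes_{R_{\red}}x^*\cF .
\]
\item[(F2)] The functor $\phi$ is fully faithful for the Tate realized Hom complexes. The cotangent complex of $\cB_x$ over $\bD(R)$ is $\phi(\bL_X)$, up to a twist that Tate realization does not see. This identification respects the universal derivations, and hence Atiyah classes.
\item[(F3)] The Poisson algebra $\Pol(X,m)$ is the limit over $\cI(X)$ of the algebras $\Pol(\cB_x)$, with transition maps given by base change. Its underlying commutative algebra is $\bigoplus_r\Gamma(X,\Sym^r(\bT_X[-m-1]))$. The space of $m$-shifted Poisson structures is $\Pois(X,m)=\MC(\Pol(X,m)_{\geq1})$.
\end{enumerate}

\subsection{The trace map}

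A map $X\to\cM_A$ is a perfect complex $\cE$ on $X$ with an action of $A$. Its derivative is the map $\bT_X\to\REnd_A(\cE)[1]$ given by the Atiyah class. We say that $X\to\cM_A$ is \emph{formally \'etale} if the derivative is an equivalence at every affine point of $X$. There are two main examples.
\begin{enumerate}
\item[(i)] If $A$ is of finite type, then $\cM_A$ is algebraic and the identity map is formally \'etale \cite[Theorem 3.6, Corollary 3.17]{TV07}.
\item[(ii)] If $A$ is proper, let $\Perf_A\subset\cM_A$ be the stack of perfect $A\otimes R$-modules. Compactness of a module can be tested modulo a square-zero ideal of $R$. So if $\Perf_A$ is algebraic, then its inclusion is formally \'etale.
\end{enumerate}
A proper algebra is of finite type if and only if it is smooth, and then $\Perf_A=\cM_A$ \cite[\S2]{TV07}.

\begin{thm}\label{thm_trace}
Let $A$ be any dg algebra, $X$ an algebraic stack, and $X\to\cM_A$ a formally \'etale map. There is a morphism of Lie algebras $\Psi:\fL\to\Pol(X,m)_{\geq1}$. Under the equivalence
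\begin{equation}\label{eq_PolN}
\Pol(X,m)_r\simeq C^{(r)}\bigl(\REnd_X(\cE^{\otimes r})\bigr)_{\Sigma_r}
\end{equation}
given by the Atiyah class, $\Psi$ is, up to a non-zero scalar, induced by $A^{\otimes r}\tau\to\REnd_X(\cE^{\otimes r})$. In particular, every $n$-pre-Calabi-Yau structure on $A$ induces a $(2-n)$-shifted Poisson structure on $X$.
\end{thm}

\begin{proof}
The triples $(\bD(R),\cB_x,\phi(\cE))$ form a diagram of families on $\cI(X)$, with $U$, $S$ and $T$ one-point sets. Its transition maps are special by (F1), because $R_{\red}\otimes_{\bD(R)}-$ detects equivalences between modules in non-negative mixed degrees.

Both $\cE$ and $\bT_X$ are perfect. Treating one tensor factor at a time, we see that the Atiyah class gives an equivalence $\bT_X[-1]^{\otimes r}\to\REnd_{A^{\otimes r}}(\cE^{\otimes r})$ at every affine point. By (F2), $\kappa$ is obtained from this map by taking sections over $\widehat X_x$, shifting, and taking $\Sigma_r$-coinvariants. So the families are \'etale. Proposition \ref{prop_glue} gives a morphism from the constant diagram $\fL$ to the diagram $\fP$. We pass to the limit, using (F3). The description of $\Psi$ is that of Corollary \ref{cor_local}.
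\end{proof}

\begin{rem}
On $\cM_A^{[0,0]}$, this description of $\Psi$ is the trace formula of \cite[\S4]{Yeu}. We do not compare the higher Lie homotopies with those of the Cartan model used there. That model also allows stacks that are not locally of finite presentation, which we do not consider.
\end{rem}

\subsection{Additive Poisson structures}

Let $\cM$ be an algebraic stack as in (i) or (ii). It is a commutative monoid under direct sum. We write $\cE_s$, for $s\in S$, for the universal modules on $\cM^S$.

Let $\cJ$ be the category whose objects are the maps $f:S\to T$ of finite sets. A morphism from $f$ to $f':S'\to T'$ is a pair of maps $\alpha:S'\to S$ and $\beta:T\to T'$ with $f'=\beta f\alpha$.

\begin{prop}\label{prop_global}
There is a diagram of packages on $\cJ$ whose terms $\fP$ and $\End^{(r)}$ at $f:S\to T$ are
\[
\mathbf P(f)=\bigoplus_{t\in T}\Pol(\cM^{S_t},m)_{\geq1},\qquad
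\mathbf E^{(r)}(f)=\bigoplus_{t\in T}\ \bigoplus_{\vec s\in S_t^r}\REnd_{\cM^{S_t}}(\cE_{\vec s}).
\]
In the $t$-th summand of \eqref{eq_sw}, $|B|$ is replaced by $\cO(\cM^{S_t})$, with transition maps given by pullback. There is a natural morphism of Lie algebras $\Psi:\fL^S\to\mathbf P(f)$, and the identification in Corollary \ref{cor_local} holds naturally on $\cJ$.
\end{prop}

\begin{proof}
Define an $\infty$-category $\cI$ as follows. An object is a shape $U\to S\to T$, together with objects $(R_t,(x_u)_{u\in U_t})$ of $\cI(\cM^{U_t})$ for $t\in T$. A morphism consists of a morphism \eqref{eq_shape}, maps $R_t\to R'_{t'}$ for $t\mapsto t'$, and equivalences $x'_{u'}\simeq\bigoplus_{u\mapsto u'}x_u$ after extension of scalars.

Put $y_s=\bigoplus_{u\mapsto s}x_u$. The point $y=(y_s)_{s\in S_t}$ of $\cM^{S_t}$ has an action of $G_{U_t}$ by signs on the summands. By naturality, $G_{U_t}$ acts on $(\bD(R_t),\cB_y,\phi(\cE_s))$. By (F1), this is a family graded by $U_t\to S_t$. It is \'etale, as in the proof of Theorem \ref{thm_trace}. The direct sum maps make these families into a diagram of systems on $\cI$.

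To see that the transition maps are special, it suffices by (F1) to examine the generators $y^*\bL$ and $y^*\cE_s$. Suppose that $y_s=\bigoplus_{s'\mapsto s}y'_{s'}$. Then the $G_{S'}$-invariant part of $\bigoplus_s\REnd_A(y_s)$ is $\bigoplus_{s'}\REnd_A(y'_{s'})$, and the part of $y_s$ of sign $s'$ is $y'_{s'}$. This is what is required. So Proposition \ref{prop_glue} gives a diagram of packages on $\cI$.

The projection $\cI\to\cJ$ is a cartesian fibration. The cartesian lift of $(\alpha,\beta)$ has $U=U'$, $x=x'$ and $R_t=R'_{\beta(t)}$. We take the right Kan extension, which is computed by limits over the fibers. The fiber over $f$ is $\prod_t\cI_{S_t}$, where $\cI_S$ consists of the triples $(U\to S,R,x)$. Each $\cI_S$ has a terminal object, with $U=S$ and $R=0$. So the limit of the $t$-th summand may be taken over $\cI_{S_t}$ alone, and the limit of the constant diagram $\fL^S$ is $\fL^S$.

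It remains to compute the other limits over $\cI_S$. Let $F$ be one of $\fP$, $\End^{(r)}$ and $|B|$ before invariants are taken, and let $F^G$ be the subdiagram of $G_U$-invariants. The diagram $F$ is pulled back along the functor $\cI_S\to\cI(\cM^S)$ given by $x\mapsto y$. This functor is a localization, being left adjoint to the inclusion of the objects with $U=S$. By (F2) and (F3), $\lim F$ is therefore the global object in the statement.

We must show that $Q=F/F^G$ has limit zero. This limit is the totalization of the limits, over the spaces of chains $i_0\to\cdots\to i_l$, of $Q(i_l)$. It suffices to treat the space of chains lying over a fixed chain $U_0\to\cdots\to U_l$. The group $G_{U_l}$ acts by signs on all such chains, by natural automorphisms of the identity. So its averaging operator $e$ acts as the identity on the cohomology of the limit. But $e$ vanishes on the cohomology of each $Q(i_l)$, so $1-e$ is an equivalence on the limit. Hence the limit is zero.
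\end{proof}

The functor $\mathbf P$ uses only the stack $\cM$, its direct sum, and the sign automorphisms of a direct sum. The map $\beta$ acts by the external sum $\boxplus$. The map $\alpha$ acts by restriction to a fixed locus, which we denote by $\oplus^*$. On underlying polyvectors, $\oplus^*$ is pullback followed by projection to the block diagonal part of the tangent complex.

\begin{defn}\label{def_additive}
The space of \emph{additive $m$-shifted Poisson structures} on $\cM$ is
\[
\Pois^{\oplus}(\cM,m)=\lim_{(S\to T)\in\cJ}\ \prod_{t\in T}\Pois(\cM^{S_t},m)=\MC\Bigl(\lim_{\cJ}\mathbf P\Bigr).
\]
\end{defn}

Write $1$ and $2$ for sets with one and two elements. The value $\pi$ of an additive structure at $(1\to1)$ is its underlying Poisson structure. The two morphisms $\id_2\to\id_1$ identify its value at $\id_2$ with $(\pi,\pi)$. The morphisms $\id_1\to(2\to1)\leftarrow\id_2$ then give the homotopy $\oplus^*\pi\simeq\pi\boxplus\pi$ of the introduction.

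\begin{thm}\label{thm_additive}
The morphism $\Psi$ of Theorem \ref{thm_trace} lifts to a morphism of Lie algebras $\Psi^{\oplus}:\fL\to\lim_{\cJ}\mathbf P$. It thus induces a map $\preCY(A,n)\to\Pois^{\oplus}(\cM,2-n)$.
\end{thm}

\begin{proof}
The diagonal maps $\fL\to\fL^S$ form a cone on $\cJ$. Compose it with the morphism $\Psi$ of Proposition \ref{prop_global}.
\end{proof}

\section{Recovering pre-Calabi-Yau structures from moduli of objects}

In this section, except in Example \ref{ex_weyl}, $A$ is proper and $\cM=\Perf_A$ is assumed to be algebraic. The last assumption holds automatically if $A$ is smooth.

\subsection{Schur-Weyl duality for the universal family}

We use the following result of Monier \cite[\S2.3]{Mon21}. Let $\cF$ be a perfect complex on a derived stack over $k$, and let $\mathbb G_m$ act by scaling on its total space. Then the graded direct image of the structure sheaf has components $\Sym^j(\cF^\vee)$, for $j\geq0$. This is compatible with base change. Applying it to one factor at a time gives the same statement for a torus that scales the summands of a finite direct sum.

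\begin{thm}\label{thm_SW}
For every finite set $S$ and every $\vec s\in S^r$, the natural map
\[
\cO(\cM^S)\otimes\bigoplus_{\sigma\in\Sigma_r,\ \sigma\vec s=\vec s}A^{\otimes r}\sigma\longrightarrow\REnd_{\cM^S}(\cE_{\vec s})
\]
is a quasi-isomorphism. The same holds on any open and closed substack.
\end{thm}

\begin{proof}
Take symbols $e_1,\ldots,e_r$, and let $V_s$ be the free $A$-module on those $e_j$ with $s_j=s$. The torus $\mathbb G_m^r$ acts on these modules, with $e_j$ of weight the $j$-th basis vector of $\mathbb Z^r$. Put $\chi=(1,\ldots,1)$. We call the sum of the coordinates of a weight its total.

Let $\cZ$ be the stack of $S$-tuples of exact triangles of perfect modules
\[
V_s\longrightarrow E_s\longrightarrow F_s\longrightarrow V_s[1].
\]
The torus acts on $\cZ$ through the $V_s$. There are two invariant maps $p,q:\cZ\to\cM^S$, recording $(E_s)$ and $(F_s)$.

A triangle is determined by its first arrow. So $p$ is the total space of $\bigoplus_j\cE_{s_j}\otimes e_j^*$. The graded functions along its fibers are $\bigotimes_j\Sym(\cE_{s_j}^\vee\otimes e_j)$, whose weights lie in $\mathbb N^r$. All weights of $V_{\vec s}=V_{s_1}\otimes\cdots\otimes V_{s_r}$ have total $r$, and this complex is perfect over $k$. Hence the equivariant sections of weight $\chi$ are
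\begin{equation}\label{eq_two}
\Gamma(\cZ,V_{\vec s}\otimes\cO)_\chi=(V_{\vec s})_\chi\otimes\cO(\cM^S),\qquad
\Gamma(\cZ,p^*\cE_{\vec s})_\chi=\REnd_{\cM^S}(\cE_{\vec s}).
\end{equation}
The complex $(V_{\vec s})_\chi$ is the sum of the summands $Ae_{\sigma(1)}\otimes\cdots\otimes Ae_{\sigma(r)}$, for $\sigma$ fixing $\vec s$. The universal arrow sends $e_j$ to the tautological section of $p^*\cE_{s_j}$, which corresponds to the identity of $\cE_{s_j}$. So the tensor product $\theta:V_{\vec s}\otimes\cO\to p^*\cE_{\vec s}$ of the universal arrows induces, on \eqref{eq_two}, the map in the statement.

A triangle is also determined by its last arrow. So $q$ is the total space of $\bigoplus_j\RHom_A(\cE_{s_j},A[1])\otimes e_j$. This complex is perfect, because the modules are perfect and $A$ is proper. The graded functions along the fibers of $q$ thus have weights in $-\mathbb N^r$.

The cone of $\theta$ has a finite filtration with graded pieces
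\[
\bigotimes_{j\in J}V_{s_j}\otimes q^*\Bigl(\bigotimes_{j\notin J}\cE_{s_j}\Bigr),\qquad J\subsetneq\{1,\ldots,r\}.
\]
Pushing forward along $q$, we see that the sections of such a piece have weights of total at most $|J|<r$. So the cone has no sections of weight $\chi$, which proves the first statement. The statement for an open and closed substack is a direct summand of it.
\end{proof}

\subsection{The converse}

Let $N$ be a contravariant functor to complexes from the category of finite sets and partially defined maps. A morphism $(\alpha,\beta):f\to f'$ in $\cJ$ gives, for each $t\in T$, a partial map from $S'_{\beta(t)}$ to $S_t$. It is $\alpha$, defined on $\alpha^{-1}(S_t)$. So we obtain a functor on $\cJ$,
\[
N^\sharp(f)=\bigoplus_{t\in T}k^{S_t}\otimes N(S_t).
\]

\begin{lem}\label{lem_vanish}
If $N$ is the constant functor $k$, then the diagonal $k\to\lim_{\cJ}N^\sharp$ is a quasi-isomorphism. If $N(\emptyset)\simeq0$, then $\lim_{\cJ}N^\sharp\simeq0$.
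\end{lem}

\begin{proof}
Let $\cJ_*$ be the category of pairs $(f,s)$ with $s\in S$, where morphisms must satisfy $\alpha(s')=s$. The projection to $\cJ$ is a cartesian fibration with discrete fibers. Put $H(f,s)=N(S_{f(s)})$. Then $N^\sharp(f)=\prod_sH(f,s)$ is the right Kan extension of $H$, so $\lim N^\sharp=\lim H$.

The category $\cJ_*$ is the twisted arrow category of pointed finite sets. It is weakly contractible, since pointed finite sets have a zero object. This proves the first statement.

For the second, let $o$ be a new element. Define endofunctors of $\cJ_*$ by
\[
\Phi(f,s)=(S\sqcup o\to T\sqcup o,\ o),\qquad\Phi'(f,s)=(S\sqcup o\to T,\ o),
\]
where $o$ is sent to $o$ in the first case and to $f(s)$ in the second. There is a natural transformation $a:\id\to\Phi'$, for which $\alpha$ sends $o$ to $s$. There is also $b:\Phi\to\Phi'$, for which $\beta$ sends $o$ to $f(s)$. All other components of $a$ and $b$ are identities. The inclusions $S_{f(s)}\subset S_{f(s)}\sqcup o$ give a natural map $c:H\Phi'\to H$.

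We have $c\circ Ha=\id$. On the other hand, $c\circ Hb$ is induced by the nowhere defined map from $S_{f(s)}$ to $\{o\}$. It factors naturally through $N(\emptyset)$, so it is null. The restriction map $\lim H\to\lim H\Phi'$ is homotopic to $\lim(Ha)$. It is also homotopic to the restriction $\lim H\to\lim H\Phi$ followed by $\lim(Hb)$. Composing with $\lim(c)$, we find that the identity of $\lim H$ is null.
\end{proof}

\begin{thm}\label{thm_converse}
The morphism $\Psi^{\oplus}:\fL\to\lim_{\cJ}\mathbf P$ is a quasi-isomorphism. Consequently,
\[
\preCY(A,n)\xrightarrow{\ \sim\ }\Pois^{\oplus}(\cM,2-n).
\]
\end{thm}

\begin{proof}
The first assertion concerns the underlying complexes, one weight $r$ at a time. By Proposition \ref{prop_global}, we have $\mathbf P_r\simeq C^{(r)}(\mathbf E^{(r)})_{\Sigma_r}$, and under this equivalence $\Psi\doteq\act$. Both $C^{(r)}$ and $\Sigma_r$-coinvariants commute with limits. So we have to compute $\lim\mathbf E^{(r)}$.

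The map \eqref{eq_sw} is natural on $\cJ$, and it is a quasi-isomorphism by Theorem \ref{thm_SW}. By Lemma \ref{lem_operations}, it reads
\[
\bigoplus_{\sigma\in\Sigma_r}A^{\otimes r}\sigma\otimes N_{|c(\sigma)|}^\sharp\xrightarrow{\ \sim\ }\mathbf E^{(r)},\qquad
N_j(S)=\cO(\cM^S)\otimes(k^S)^{\otimes(j-1)}.
\]
For $j\geq2$ we have $N_j(\emptyset)=0$. For $j=1$, the cone of the unit map $k\to N_1$ vanishes at $\emptyset$, because $\cM^\emptyset$ is a point. By Lemma \ref{lem_vanish}, only the $r$-cycles contribute to the limit, and the diagonal map
\[
\bigoplus_{\sigma\text{ an $r$-cycle}}A^{\otimes r}\sigma\longrightarrow\lim_{\cJ}\mathbf E^{(r)}
\]
is a quasi-isomorphism. The $r$-cycles form a single conjugacy class, with centralizer $C_r$. Hence $\act$ induces a quasi-isomorphism
\[
\fL_r=C^{(r)}(A^{\otimes r}\tau)_{C_r}\xrightarrow{\ \sim\ }C^{(r)}\Bigl(\lim_{\cJ}\mathbf E^{(r)}\Bigr)_{\Sigma_r}\simeq\lim_{\cJ}\mathbf P_r .
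\]
This proves the first assertion. The second follows by applying $\MC$.
\end{proof}

\subsection{Arbitrary Poisson structures}

\begin{thm}\label{thm_retract}
Let $A$ be smooth and proper, and let $\cN\subset\cM_A$ be open and closed.
\begin{enumerate}
\item The map of commutative algebras $\cO(\cN)\otimes\Sym(\fL)\to\Pol(\cN,m)$ induced by $\Psi$ is a quasi-isomorphism.
\item Every $k$-point of $\cN$ determines a left inverse to the morphism of Lie algebras $\Psi:\fL_{\geq2}\to\Pol(\cN,m)_{\geq2}$, and hence to the map $\preCY(A,n)\to\Pois(\cN,2-n)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $A$ is a perfect bimodule, $C^{(r)}$ commutes with tensoring by a complex, and takes external tensor products of bimodules to tensor products. So \eqref{eq_PolN} and Theorem \ref{thm_SW} give
\[
\Pol(\cN,m)_r\simeq\cO(\cN)\otimes\Bigl(\bigoplus_{\sigma\in\Sigma_r}\ \bigotimes_{z\in c(\sigma)}C^{(|z|)}\bigl(A^{\otimes|z|}z\bigr)\Bigr)_{\Sigma_r},
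\]
where $|z|$ is the length of the cycle $z$. If $\sigma$ has $e_j$ cycles of length $j$, then its centralizer is $\prod_jC_j\wr\Sigma_{e_j}$. So its conjugacy class contributes $\cO(\cN)\otimes\bigotimes_j\Sym^{e_j}(\fL_j)$. Under \eqref{eq_PolN}, products of polyvectors correspond to tensor products of endomorphisms. By Theorem \ref{thm_trace}, the map in (1) is therefore a non-zero multiple of the identity on each of these summands.

(2) Choose a cell resolution $P$ of $\Pol(\cN,m)$ among Poisson algebras in weights $\geq0$. As a graded commutative algebra, $P$ is free on the Lie words in the cells. Ordering these words by their multisets of cells shows that $P_0$ is semi-free over $k$, and that $P$ is semi-free over $P_0$. The $k$-point is thus represented by an algebra map $P_0\to k$. Represent $\Psi$ by a strict Lie map $L\to P_{\geq1}$, where $L$ is a cofibrant resolution of $\fL$.

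Put $Q=P_{\geq1}/(P_{\geq1})^2$. By the Leibniz rule, $(P_{\geq1})^2$ is a Lie ideal of $P_{\geq1}$, so $Q$ is a Lie algebra. Let $u,v$ have weight $\geq2$, and let $g\in P_0$. Then $\{u,gv\}=\{u,g\}v\pm g\{u,v\}$, and the first term lies in $(P_{\geq1})^2$. So the bracket of $Q_{\geq2}$ is $P_0$-linear.

By (1), $P_0\otimes\Sym(L)\to P$ is a quasi-isomorphism of cofibrant augmented $P_0$-algebras. It therefore induces a quasi-isomorphism $P_0\otimes L\to Q$ on indecomposables. We obtain maps of Lie algebras under $L_{\geq2}$,
\[
P_{\geq2}\longrightarrow Q_{\geq2}\xleftarrow{\ \sim\ }P_0\otimes L_{\geq2}\longrightarrow L_{\geq2}.
\]
Their composite is the required left inverse.
\end{proof}

Combining Theorems \ref{thm_converse} and \ref{thm_retract}, we have

\begin{cor}
Let $A$ be smooth and proper. Then $\Psi$ is a bijection from the equivalence classes of $n$-pre-Calabi-Yau structures on $A$ onto the equivalence classes of those $(2-n)$-shifted Poisson structures on $\cM_A$ that underlie an additive structure.
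\end{cor}

We end by showing that neither additivity nor properness can be omitted from Theorem \ref{thm_intro}(2).

\begin{exmp}\label{ex_point}
Let $A=k$ and $n=0$. The word $\lambda=\xi\xi$ is a pre-Calabi-Yau structure. Its class in $H^*(\fL_2)$ is non-zero, so it is not equivalent to $0$. The stack $\cM_k$ is the disjoint union of the substacks of complexes with a given Euler characteristic. Take $\Psi(\lambda)$ on one of them, and $0$ on the others. If this Poisson structure came from a pre-Calabi-Yau structure, then by Theorem \ref{thm_retract}(2) the latter would be equivalent to both $\lambda$ and $0$. So it does not.
\end{exmp}

\begin{exmp}\label{ex_weyl}
Let $A=k\langle u,v\rangle/(uv-vu-1)$ be the Weyl algebra, which is of finite type. It has no non-zero finite dimensional modules over any extension of $k$. So $\cM_A$ is a point, and $\Pois^{\oplus}(\cM_A,0)$ is contractible. On the other hand, $A$ is $2$-Calabi-Yau, so it has a non-degenerate $2$-pre-Calabi-Yau structure \cite{Pri20,KTV2}. Such a structure is not equivalent to $0$. Hence the map of Theorem \ref{thm_intro}(1) is not injective on connected components.
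\end{exmp}

\end{document}
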